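\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{CAT(0) symmetric spaces without local compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study separable complete CAT(0) spaces in which the geodesic symmetry at each point is a well-defined isometry. We assume no manifold structure, no local compactness and no lower curvature bound. If such a space contains no infinite dimensional flat, it is a finite product of a Euclidean space, of finite dimensional symmetric spaces of noncompact type and of the classical infinite dimensional symmetric spaces of finite rank. In any rank, the tangent cones are Hilbert spaces, the exponential maps are homeomorphisms and there is a Cartan decomposition. The space is Riemannian exactly when the symmetries depend uniformly continuously on their centers.
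\end{abstract}
\maketitle

\section{Introduction}

\subsection{CAT(0) symmetric spaces}
\'E.~Cartan singled out symmetric spaces by requiring that the geodesic symmetry at each point be an isometry. This condition involves only distances and geodesics, and H.~Busemann began to investigate how much of Cartan's theory follows from it alone (see \cite{BP}). A proper metric space has a locally compact isometry group, so the solution of Hilbert's fifth problem can supply the missing differentiable structure. In nonpositive curvature, a theorem of P.-E.~Caprace and N.~Monod \cite[Theorem 1.1]{CM} implies in this way that a proper CAT(0) space with a symmetry at every point is Riemannian.

In infinite dimension, P.~de la Harpe \cite{dlH} constructed analogs of the classical symmetric spaces, and M.~Gromov \cite[\S6]{Gro} drew attention to those of finite rank, whose geometry is developed in \cite{D13}. B.~Duchesne \cite{D15} then classified the separable simply connected Riemannian symmetric spaces whose curvature operator has a fixed sign. His starting point is a smooth Hilbert manifold, but he also considers the following purely metric notion.

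\begin{defi}
A \emph{CAT(0) symmetric space} is a complete CAT(0) space $X$ in which each point $x$ is the only fixed point of some involutive isometry $\sigma_x$. It is \emph{non-branching} if two geodesics which agree on a nontrivial interval agree wherever both are defined.
\end{defi}

The non-branching condition amounts to Cartan's requirement that $\sigma_x$ reverse every geodesic through $x$. Duchesne observed that the space $L^2([0,1],\mathbb H)$ of square integrable maps to the hyperbolic plane is a CAT(0) symmetric space which is not a Riemannian manifold \cite[\S4.3]{D15}. It is separable and non-branching. So the conclusion of Caprace and Monod fails without local compactness, and the main tool of their proof is no longer available. We show that it can fail only in the presence of infinite dimensional flats, and we determine exactly when it fails.

\subsection{Finite rank}
A \emph{flat} is a subset isometric to a real Hilbert space, of finite or infinite dimension. For $1\le p<\infty$ and $\K$ the real, complex or quaternionic numbers, $X_p(\K)$ is the symmetric space of positive definite $p$-planes for a Hermitian form of signature $(p,\infty)$ on a separable Hilbert space over $\K$.

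\begin{theorem}\label{finite}
Let $X$ be a separable non-branching CAT(0) symmetric space which contains no infinite dimensional flat. Then $X$ is isometric to a finite product
\[\R^n\times M_1\times\dots\times M_k,\]
where each $M_i$ is an irreducible finite dimensional Riemannian symmetric space of noncompact type or is homothetic to some $X_p(\K)$.
\end{theorem}

For spaces of finite rank, this decomposition was obtained in \cite[\S1.2]{D15} under the assumptions that $X$ is a Riemannian manifold and that its curvature operator is nonpositive. Both properties are now part of the conclusion. In rank one we get a metric characterization of hyperbolic spaces.

\begin{coro}
A separable non-branching CAT(0) symmetric space which contains no Euclidean plane, for instance a Gromov hyperbolic one, is a point, a line, or is homothetic to the octonionic hyperbolic plane or to a real, complex or quaternionic hyperbolic space of finite or infinite dimension.
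\end{coro}

\begin{rema}
The hypotheses ``separable'' and ``non-branching'' cannot both be dropped. An asymptotic cone of $\mathbb H$ is a real tree and a CAT(0) symmetric space.
\end{rema}

\subsection{Arbitrary rank}
Part of Cartan's theory holds in all cases, Riemannian or not.

\begin{theorem}\label{structure}
Let $X$ be a separable non-branching CAT(0) symmetric space, let $o\in X$ and let $K$ be the group of isometries fixing $o$.
\begin{enumerate}[(i)]
\item The tangent cone $T_o$ is a Hilbert space.
\item The exponential map is defined on all of $T_o$ and is a homeomorphism onto $X$.
\item There is a flat $E$ through $o$ such that $K\cdot E$ is dense in $X$.
\end{enumerate}
\end{theorem}

Next, we recognize the Riemannian spaces. As in \cite{D15}, Riemannian manifolds are smooth and modeled on Hilbert spaces, and $\prod^2$ denotes the Hilbertian product.

\begin{theorem}\label{riemannian}
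A separable non-branching CAT(0) symmetric space $X$ is isometric to a Riemannian symmetric space if and only if the map $(x,y)\mapsto\sigma_xy$ is uniformly continuous on $B\times B$ for some ball $B$ of positive radius. In this case
\[X\simeq\mathcal H\times{\prod_i}^2M_i,\]
where $\mathcal H$ is a Hilbert space and each $M_i$ is an irreducible finite dimensional symmetric space of noncompact type or is homothetic to one of
\begin{gather*}
GL^2_\infty(\R)/O^2(\infty),\quad GL^2_\infty(\C)/U^2(\infty),\quad U^{*\,2}(\infty)/Sp^2(\infty),\quad X_p(\K)\ \ (1\le p\le\infty),\\
O^{*\,2}(\infty)/U^2(\infty),\quad O^2_\infty(\C)/O^2(\infty),\quad Sp^2_\infty(\R)/U^2(\infty),\quad Sp^2_\infty(\C)/Sp^2(\infty).
\end{gather*}
\end{theorem}

The spaces of this list are described in \cite[\S4.2]{D15}. The closest earlier result is \cite[Proposition 3.9]{D11}: a non-branching CAT(0) symmetric space of \emph{bounded curvature}, in the sense of \cite[\S4.3]{D15}, is homeomorphic to a Hilbert space through its exponential map. For separable spaces, Theorem \ref{structure} removes the curvature bound. With that bound, Theorem \ref{riemannian} shows that the space is Riemannian. Indeed, for $x,x',y$ in a small ball, the bound implies that the comparison angle at $y$ between $\sigma_xy$ and $\sigma_{x'}y$ is at most twice the one between $x$ and $x'$, so that $d(\sigma_xy,\sigma_{x'}y)\le4d(x,x')$.

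We leave two problems open.

\begin{question}
Is every separable CAT(0) symmetric space non-branching? Can the non-Riemannian ones be classified, for instance by means of von Neumann algebras with a trace?
\end{question}

\subsection{Comments}
The central step is Proposition \ref{rays}, which says that asymptotic rays are congruent up to an arbitrarily small error. It replaces the Iwasawa decomposition and leads to Theorem \ref{structure}. If the flat $E$ has finite dimension, its compact balls are a substitute for local compactness and give uniform continuity. In Section \ref{smooth} we upgrade uniform continuity to analyticity.

Several ideas have older models. The use of convexity to find points with a Euclidean behavior is familiar from \cite{LN}. Finding flats by maximizing a linear form on an orbit goes back to G.~Hunt \cite{Hunt}. Lemma \ref{straight} plays the role of the Gleason lemmas in Hilbert's fifth problem \cite{Tao}, and uniform continuity as a replacement for local compactness was studied by P.~Enflo (see \cite[Chapter 17]{BL}). The last step relies on Duchesne's classification and on a finiteness theorem for Lie algebras \cite{CSUW,ZK}. CAT(0) spaces with Hilbertian tangent cones, such as the spaces $L^2([0,1],M)$, also appear in work on the Novikov conjecture \cite{GWY}.

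\section{Symmetries and tangent cones}

From now on $X$ is a separable non-branching CAT(0) symmetric space with more than one point, $G$ is its isometry group, $o$ is a base point and $K$ is its stabilizer. Our reference for CAT(0) spaces is \cite{BH}. A \emph{line} is a geodesic $\R\to X$ of constant speed, possibly zero. Balls are closed, and $m(x,y)$ is the midpoint of $x$ and $y$. We often use the convexity of the distance between two geodesics and the inequality
\begin{equation}\label{CN}
d(z,m(x,y))^2\le\tfrac12d(z,x)^2+\tfrac12d(z,y)^2-\tfrac14d(x,y)^2 .
\end{equation}

\subsection{Transvections}
The midpoint of $y$ and $\sigma_xy$ is fixed by $\sigma_x$, so it is $x$. Hence every nontrivial geodesic segment extends to a line, which is unique, and $\sigma_xy$ is the only point $z$ such that $m(y,z)=x$. It follows that $g\sigma_xg^{-1}=\sigma_{gx}$ for $g\in G$. Moreover $\sigma_{m(x,y)}$ exchanges $x$ and $y$, so $G$ is transitive.

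\begin{lemm}\label{continuous}
The map $\mu\colon(x,y)\mapsto\sigma_xy$ is continuous.
\end{lemm}
\begin{proof}
With the topology of pointwise convergence, $G$ is a Polish group which acts continuously and transitively on the Polish space $X$. By Effros' theorem \cite{Eff}, the orbit maps are open. So if $x_n\to x$, there are $g_n\to1$ with $g_nx=x_n$, and $\sigma_{x_n}=g_n\sigma_xg_n^{-1}\to\sigma_x$. Joint continuity follows because the symmetries are isometries.
\end{proof}

Let $\gamma$ be a line. The relation $\sigma_{\gamma(s)}\sigma_{\gamma(t)}\sigma_{\gamma(s)}=\sigma_{\gamma(2s-t)}$ shows that $\sigma_{\gamma((k+1)s)}\sigma_{\gamma(ks)}$ does not depend on $k\in\mathbb Z$. Together with Lemma \ref{continuous}, this shows that the \emph{transvections} $\sigma_{\gamma(t/2)}\sigma_{\gamma(0)}$, $t\in\R$, form a one-parameter group which translates $\gamma$. In particular, two ordered pairs of points of $\gamma$ at the same distance are congruent under $G$.

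\subsection{Tangent cones}
The tangent cone $T_x$ is the completion of the Euclidean cone over the space of directions at $x$. It is a CAT(0) space \cite[II.3.19]{BH}. We write $|u|$ for the distance to the apex and $\langle u,v\rangle=|u||v|\cos\angle(u,v)$. The map $\log_x\colon X\to T_x$ sends $y$ to the initial velocity of the geodesic $[0,1]\to X$ from $x$ to $y$. It is $1$-Lipschitz with dense image. For two lines issued from $x$,
\begin{equation}\label{cone}
d(\log_x\gamma(1),\log_x\gamma'(1))=\lim_{t\to0^+}d(\gamma(t),\gamma'(t))/t,
\end{equation}
and the first variation formula \cite[II.3.6]{BH} reads
\begin{equation}\label{firstvar}
\frac{d}{dt}\Big|_{0^+}\tfrac12d(\gamma(t),y)^2=-\langle\log_x\gamma(1),\log_xy\rangle .
\end{equation}

\begin{prop}\label{hilbert}
The cone $T_x$ is a Hilbert space with scalar product $\langle\ ,\ \rangle$, and $\sigma_x$ acts on it as $-\mathrm{Id}$.
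\end{prop}
\begin{proof}
Let $\gamma$ be a line and $u_t^\pm=\log_{\gamma(t)}\gamma(t\pm1)$. The convex function $t\mapsto d(\gamma(t),y)^2$ is differentiable outside a countable set. So there is $t$ at which it is differentiable for all $y$ in a dense subset of $X$. By \eqref{firstvar} and density, $\langle u_t^-,\cdot\rangle=-\langle u_t^+,\cdot\rangle$ on $T_{\gamma(t)}$. Using transvections, this holds for every $t$. By density again,
\[\langle\sigma_xu,\cdot\rangle=-\langle u,\cdot\rangle\qquad\text{for all }u\in T_x .\]
The function $-\langle u,\cdot\rangle$ is a nonnegative multiple of a Busemann function of $T_x$, so it is convex. Its opposite is convex as well, so $\langle u,2m(v,w)\rangle=\langle u,v\rangle+\langle u,w\rangle$. Thus the functions $\langle\cdot,v\rangle$, $v\in T_x$, form a vector space. Since $d(u,v)^2=\langle u,u\rangle-2\langle u,v\rangle+\langle v,v\rangle$, the map $v\mapsto\langle\cdot,v\rangle$ is injective. It identifies $T_x$ with a vector space on which $\langle\ ,\ \rangle$ is a scalar product inducing the distance.
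\end{proof}

We set $\p=T_o$ and $\log=\log_o$. The group $K$ acts on $\p$ by orthogonal transformations and $\log$ is equivariant.

\section{Asymptotic rays and the exponential map}

\subsection{Congruence of asymptotic rays}
We need the following form of the differentiability of Lipschitz curves (compare \cite{Lyt}).

\begin{lemm}\label{curve}
Let $c$ be a Lipschitz curve in $X$. For almost every $s$, the speed $v=\lim_{\epsilon\to0}d(c(s+\epsilon),c(s))/|\epsilon|$ exists and the following holds. For each $\eta>0$ there are a line $\ell$ with $\ell(0)=c(s)$ and a sign such that $d(c(s+\epsilon),\ell(\epsilon))\le\eta|\epsilon|$ for all small $\epsilon$ of this sign.
\end{lemm}
\begin{proof}
For almost every $s$, the speed exists and equals $\sup_z|\frac{d}{ds}d(c(s),z)|$, where $z$ ranges over a countable dense subset of the curve \cite[proof of Theorem 1.1.2]{AGS}. If $v=0$, take $\ell$ constant. Otherwise let $0<\delta<v$, and choose $z$ and a sign such that $d(c(s+\epsilon),z)\le d(c(s),z)-(v-\delta)|\epsilon|$ for small $\epsilon$ of this sign. The cosine of the comparison angle at $c(s)$ between $c(s+\epsilon)$ and $z$ is then at least $1-\delta/v-o(1)$. Let $\ell$ be the line of speed $v$ which leaves $c(s)$ towards $z$ for parameters of this sign. The CAT(0) inequality gives $d(c(s+\epsilon),\ell(\epsilon))^2\le(2\delta v+o(1))\epsilon^2$.
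\end{proof}

\begin{prop}\label{rays}
Let $\xi\in\partial X$ and let $\rho_x$ denote the unit speed ray from $x$ to $\xi$. For all $x,y\in X$ and $L>0$, there are $g_n\in G$ such that $g_ny=x$ and $g_n\rho_y(L)\to\rho_x(L)$.
\end{prop}
\begin{proof}
Consider the pseudometric on pairs of points
\[\Delta\big((a,b),(a',b')\big)=\inf_{g\in G}\big(d(ga,a')+d(gb,b')\big).\]
Let $s\mapsto x_s$ be the unit speed geodesic from $x$ to $y$. The curves $c_j(s)=\rho_{x_s}(jL)$, $j\geq0$, are $1$-Lipschitz, and $d(c_j(s),c_j(s'))$ is nonincreasing in $j$. The function
\[\psi(s)=\Delta\big((c_0(0),c_1(0)),(c_0(s),c_1(s))\big)\]
is Lipschitz. We claim that it vanishes. It suffices to prove that $\psi'(s)=0$ whenever $\psi$ is differentiable at $s$ and Lemma \ref{curve} applies at $s$ to all the $c_j$.

Fix such an $s$ and $\eta>0$. The speeds $v_j$ of the curves $c_j$ at $s$ are nonincreasing, so they converge, and there is $j\geq1$ with $v_{j-1}^2+v_{j+1}^2-2v_j^2\le\eta^2$. Let $\ell$ be the line given by Lemma \ref{curve} for $c_j$. Up to reversing the parameter, the sign is positive. For small $\epsilon>0$ and $i=-1,0,1$, set
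\[a_i=c_{j+i}(s),\quad b_i=c_{j+i}(s+\epsilon),\quad p=m(a_{-1},b_1),\quad q=\ell(\epsilon/2).\]
By convexity, $d(p,a_0)\le\frac12d(a_1,b_1)$ and $d(p,b_0)\le\frac12d(a_{-1},b_{-1})$. So \eqref{CN} gives
\[d(p,m(a_0,b_0))^2\le\tfrac18(v_{j+1}^2+v_{j-1}^2-2v_j^2)\epsilon^2+o(\epsilon^2)\le\eta^2\epsilon^2 .\]
Since $d(b_0,\ell(\epsilon))\le\eta\epsilon$, we get $d(p,q)\le2\eta\epsilon$.

The function $f(t)=d(\sigma_p\ell(t),\sigma_q\ell(t))$ is convex, and $f(\epsilon/2)=2d(p,q)\le4\eta\epsilon$. As $\epsilon\to0$, both $p$ and $q$ tend to $a_0$, so $f(-1)\to0$ by Lemma \ref{continuous}. Therefore
\[d(\sigma_pa_0,\ell(\epsilon))=f(0)\le f(\epsilon/2)+\tfrac\epsilon2f(-1)\le5\eta\epsilon\]
for small $\epsilon$. Thus $\sigma_p$ sends $a_{-1}$ to $b_1$, and it sends $a_0$ within $6\eta\epsilon$ of $b_0$. Now $(a_0,a_{-1})$ is congruent to $(c_0(s),c_1(s))$ and $(b_0,b_1)$ is congruent to $(c_0(s+\epsilon),c_1(s+\epsilon))$. Hence $|\psi'(s)|\le6\eta$, and the claim follows.

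We obtain $g_n\in G$ with $g_ny\to x$ and $g_n\rho_y(L)\to\rho_x(L)$. It remains to multiply $g_n$ on the left by $\sigma_x\sigma_{m(x,g_ny)}$, which tends to the identity and sends $g_ny$ to $x$.
\end{proof}

\subsection{The exponential map}
The map $\mu$ need not be uniformly continuous on bounded sets, but it becomes so after composition with a Busemann function.

\begin{lemm}\label{busemann}
Let $b$ be a Busemann function. Let $(x_n),(x_n'),(y_n)$ be bounded sequences with $d(x_n,x_n')\to0$ and let $g_n=\sigma_{x_n'}\sigma_{x_n}$. Then $b(g_ny_n)-b(y_n)\to0$.
\end{lemm}
\begin{proof}
We use the rays $\rho_x$ to the center of $b$. Fix $L>0$ and set $z_n=\rho_{x_n}(L)$. By Proposition \ref{rays}, there are $h_n\in G$ with $h_nx_n=o$ and $h_nz_n\to\rho_o(L)$. Since $h_ng_nh_n^{-1}=\sigma_{h_nx_n'}\sigma_o\to1$, we have $d(g_nz_n,z_n)\to0$. Hence $d(g_ny_n,z_n)-d(y_n,z_n)\to0$.

For $x,y\in X$, the function $t\mapsto d(y,\rho_x(t))^2-t^2$ is convex, with slope $2(b(y)-b(x))$ at infinity. This gives the upper bound in
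\[0\le d(y,\rho_x(L))-L-(b(y)-b(x))\le d(x,y)^2/2L,\]
and the lower bound holds because $b$ is $1$-Lipschitz. So $\limsup|b(g_ny_n)-b(y_n)|=O(1/L)$, and $L$ is arbitrary.
\end{proof}

\begin{prop}\label{homeo}
The map $\log\colon X\to\p$ is a homeomorphism.
\end{prop}
\begin{proof}
It is continuous with dense image and $X$ is complete. So it suffices to show that a sequence in $X$ is Cauchy as soon as its image converges. If not, there are $u\in\p$, $c>0$ and sequences $(y_n),(y_n')$ such that $\log y_n\to u$, $\log y_n'\to u$ and $d(y_n,y_n')\geq c$.

We have $d(\sigma_oy_n,y_n')\geq|\log y_n+\log y_n'|\to2|u|$. By \eqref{CN}, the points $x_n=m(\sigma_oy_n,y_n')$ tend to $o$. With $g_n=\sigma_{x_n}\sigma_o$, we have
\[y_n'=g_ny_n,\qquad y_n'':=\sigma_{y_n'}y_n=g_n(\sigma_{y_n}g_n^{-1}\sigma_{y_n})y_n .\]
The isometry in parentheses is the product of the symmetries at $\sigma_{y_n}o$ and $\sigma_{y_n}x_n$. By Lemma \ref{busemann}, the values of any Busemann function $b$ at $y_n,y_n',y_n''$ differ by $o(1)$. These three points are equally spaced on a line. If $p_n=m(y_n,y_n')$, convexity gives $b(y_n')\le\frac23b(p_n)+\frac13b(y_n'')$, and so $b(p_n)\geq b(y_n)-o(1)$.

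Take for $b$ the Busemann function of the ray from $o$ with unit initial vector $e$. Since $\log$ is $1$-Lipschitz, $b(y)\geq-\langle e,\log y\rangle$. Using \eqref{CN} once more,
\[-\langle e,u\rangle\le\liminf b(p_n)\le\limsup d(o,p_n)\le\big(|u|^2-c^2/4\big)^{1/2}.\]
Such vectors $e$ are dense in the unit sphere, which is a contradiction.
\end{proof}

We denote by $\exp_x$ the inverse of $\log_x$ and set $\exp=\exp_o$. For $v\in\p$, let
\[\gamma_v(t)=\exp(tv),\qquad\tau_v=\sigma_{\exp(v/2)}\sigma_o .\]
Then $t\mapsto\tau_{tv}$ is a one-parameter group, $\tau_vo=\exp v$ and $\sigma_o\tau_v\sigma_o=\tau_{-v}$.

\begin{rema}
It is stated in \cite[\S4.3]{D15} that the exponential map of $L^2([0,1],\mathbb H)$ is not continuous. The example given there shows only that it is not uniformly continuous on bounded sets. Its continuity can be checked directly by dominated convergence.
\end{rema}

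\section{Flats}

We will use twice the following classical facts, due to Asplund and \v Smulian (see \cite[Chapters 2 and 5]{Ph}).

\begin{lemm}\label{smulian}
Let $S$ be a nonempty bounded subset of a Hilbert space. The function $v\mapsto\sup_{s\in S}\langle s,v\rangle$ is Fr\'echet differentiable on a dense $G_\delta$ set. If $v$ is a point of differentiability, every sequence in $S$ along which $\langle\cdot,v\rangle$ tends to its supremum converges in norm to the gradient at $v$.
\end{lemm}

For a unit vector $v\in\p$, let $\xi_v=\gamma_v(+\infty)$ and let $P(v)$ be the union of the lines parallel to $\gamma_v$. This is a closed convex set which splits as a product $\R\times Y$ along these lines \cite[II.2.14]{BH}. A point $x$ lies in $P(v)$ if and only if $\sigma_x\xi_{-v}=\xi_v$, that is, if and only if $\sigma_x\sigma_o$ fixes $\xi_v$.

\begin{lemm}\label{commute}
Let $v,w$ be unit vectors such that $w$ is the only maximum point of $\langle\cdot,v\rangle$ on the closed orbit $\overline{Kw}$. Then $\gamma_w\subset P(v)\subset P(w)$.
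\end{lemm}
\begin{proof}
Let $g\in G$ and write $g\xi_w=\xi_{w'}$. Proposition \ref{rays}, applied to the rays from $o$ and $go$ to $g\xi_w$, gives $k_n=g_ng\in K$ with $k_nw\to w'$. So $w'\in\overline{Kw}$, and the hypothesis yields
\begin{equation}\label{rigid}
\angle_o(\xi_v,g\xi_w)\le\angle_o(\xi_v,\xi_w)\ \Longrightarrow\ g\xi_w=\xi_w .
\end{equation}

The angle $\angle_x(\xi_{-v},\xi_w)$ does not decrease when $x$ moves along a ray towards $\xi_{-v}$ \cite[II.9.8]{BH}. For $t\geq0$, we get
\[\angle_o(\xi_{-v},\tau_{tv}\xi_w)=\angle_{\gamma_v(-t)}(\xi_{-v},\xi_w)\geq\angle_o(\xi_{-v},\xi_w).\]
Since $T_o$ is a Hilbert space, we may pass to supplementary angles, and \eqref{rigid} shows that $\tau_{tv}$ fixes $\xi_w$. This holds then for all $t\in\R$, so $\gamma_v\subset P(w)$. By the splitting of $P(w)$, the lines $\gamma_v$ and $\gamma_w$ lie in a common flat. Therefore $\gamma_w\subset P(v)$, and $\angle_o(\xi_v,\xi_w)$ is equal to the Tits angle $\sup_x\angle_x(\xi_v,\xi_w)$.

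If $g$ fixes $\xi_v$, then $\angle_o(\xi_v,g\xi_w)=\angle_{g^{-1}o}(\xi_v,\xi_w)\le\angle_o(\xi_v,\xi_w)$, so $g$ fixes $\xi_w$ by \eqref{rigid}. Taking $g=\sigma_x\sigma_o$ with $x\in P(v)$, we obtain $P(v)\subset P(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Points (i) and (ii) are Propositions \ref{hilbert} and \ref{homeo}. Let $(u_j)$ be a dense sequence in the unit sphere of $\p$. By Lemma \ref{smulian}, Baire's theorem and homogeneity, there is a unit vector $v$ such that $\langle\cdot,v\rangle$ has exactly one maximum point $w_j$ on each $\overline{Ku_j}=\overline{Kw_j}$.

By Lemma \ref{commute}, each point of $P(v)$ lies on a line parallel to $\gamma_{w_j}$. This line is contained in $P(v)$, which is closed, convex and contains $\gamma_{w_j}$. So the translations along the first factor of $P(w_j)$ restrict to Clifford translations of $P(v)$. The Clifford translations of a complete CAT(0) space form a group whose orbits are flats \cite[II.6.15]{BH}. The orbit $E$ of $o$ in $P(v)$ is thus a flat containing all the lines $\gamma_{w_j}$. Hence $K\log E$ is dense in $\p$, and $K\cdot E$ is dense in $X$.
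\end{proof}

\section{Construction of a Riemannian metric}\label{smooth}

In this section we assume that $\mu$ is uniformly continuous on $B\times B$ for some ball $B$ of positive radius. By homogeneity, it is uniformly continuous on $\{d(x,y)\le r\}$ for some $r>0$. If $d(x,y)\le nr$, then $\sigma_xy$ is obtained by $n$ applications of $\mu$, starting from $x$ and the point of $[x,y]$ at distance $d(x,y)/n$ from $x$. So $\mu$ is uniformly continuous on all bounded sets, and for every $R$,
\[D_R(t)=\sup\{d(\tau_vy,y);\ |v|\le t,\ y\in B(o,R)\}\]
tends to $0$ with $t$. The letter $C$ denotes constants which depend only on $X$ and on the radius of the ball in which we work.

\subsection{A differentiable structure}

\begin{lemm}\label{straight}
If $g\in G$ moves every point of $B(y,1)$ by at most $\delta\le1$, then
\[d(g^2y,\sigma_{gy}y)\le2\delta\,d(y,gy).\]
\end{lemm}
\begin{proof}
Let $\epsilon=d(y,gy)\le\delta$ and let $\ell$ be a unit speed line with $\ell(0)=y$ and $\ell(\epsilon)=gy$. The convex function $t\mapsto d(g\ell(t),\ell(t+\epsilon))$ vanishes at $0$ and is at most $2\delta$ at $1$. Its value at $\epsilon$ is the left-hand side.
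\end{proof}

\begin{lemm}\label{lipschitz}
For $x,x',y\in B(o,R)$, one has $d(\sigma_xy,\sigma_{x'}y)\le2(1+Cd(x,y))\,d(x,x')$.
\end{lemm}
\begin{proof}
Since $d(y,\sigma_{gy}y)=2d(y,gy)$, Lemma \ref{straight} applied to $g=\tau_v$ gives
\[D_R(2t)\geq2(1-D_{R+1}(t))D_R(t)\qquad\text{if }D_{R+1}(t)\le1 .\]
Choose $t_0>0$ with $D_{R+2}(t_0)\le1/4$ and set $t_k=2^{-k}t_0$. The inequality for $R+1$ shows that $D_{R+1}(t_k)\le\frac14(2/3)^k$. So the product $\prod_k(1-D_{R+1}(t_k))$ is positive, and the inequality for $R$ shows that $2^kD_R(t_k)$ is bounded. As $D_R$ is nondecreasing and $D_R(t)\le t+2R$, we get $D_R(t)\le Ct$ for all $t$.

By homogeneity, the convex function $y\mapsto d(\sigma_xy,\sigma_{x'}y)$ is therefore at most $Cd(x,x')$ on $B(x,2R)$. It equals $2d(x,x')$ at $x$. We conclude by convexity along the rays issued from $x$.
\end{proof}

\begin{lemm}\label{midpoint}
The map $\exp$ is Lipschitz on bounded sets, and for $x,x'\in B(o,R)$,
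\[\big|\log m(x,x')-\tfrac12(\log x+\log x')\big|\le Cd(x,x')^2 .\]
\end{lemm}
\begin{proof}
Let $F(x)=\sigma_xo$, so that $F(\exp u)=\exp2u$. Let $u=\log x$, $u'=\log x'$, $x_k=\exp(2^{-k}u)$ and $x_k'=\exp(2^{-k}u')$. By Lemma \ref{lipschitz}, $d(x_k,x_k')\le2(1+C2^{-k})d(x_{k+1},x_{k+1}')$. By \eqref{cone}, $2^kd(x_k,x_k')\to|u-u'|$. Hence $d(x,x')\le C|u-u'|$.

Let $p=m(x,x')$ and $g=\sigma_p\sigma_x=\sigma_{x'}\sigma_p$. Then $F(p)=gF(x)$ and $F(x')=g^2F(x)$, and $g$ moves the points of $B(F(x),1)$ by at most $Cd(x,x')$. Lemma \ref{straight} gives $d(F(x'),\sigma_{F(p)}F(x))\le Cd(x,x')^2$ when $d(x,x')$ is small, and this is obvious otherwise. Taking midpoints with $F(x)$,
\[d\big(m(F(x),F(x')),F(p)\big)\le Cd(x,x')^2 .\]
Apply this to $x_{k+1},x_{k+1}'$ and compose with $\log$. With $p_k=m(x_k,x_k')$, we find
\[|2^k\log p_k-2^{k+1}\log p_{k+1}|\le C2^{-k}d(x,x')^2 .\]
The distances from $2^k\log p_k$ to $u$ and to $u'$ are at most $2^{k-1}d(x_k,x_k')$, which tends to $\frac12|u-u'|$. So $2^k\log p_k\to\frac12(u+u')$, and it remains to sum over $k$.
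\end{proof}

\begin{lemm}\label{C1}
The charts $\log_x$, $x\in X$, form a $C^1$ atlas, for which $\mu$ and all isometries are $C^1$.
\end{lemm}
\begin{proof}
Let $f=\log_x\circ\exp_y$. All estimates below are uniform when points and vectors stay in bounded sets. By Lemma \ref{midpoint} at $x$ and at $y$, the map $f$ is Lipschitz and
\[\big|f(\tfrac{u+v}2)-\tfrac12(f(u)+f(v))\big|\le C|u-v|^2 .\]
For a unit vector $e$, the two functions $\pm\langle f,e\rangle+4C|\cdot|^2$ are thus continuous and convex on the ball considered. They have subgradients, so $\langle f,e\rangle$ has a first order expansion with remainder at most $4C|h|^2$. As $e$ is arbitrary, $f$ is differentiable and $|f(u+h)-f(u)-d_uf(h)|\le4C|h|^2$.

Since $\sigma_xy=\exp_x(-\log_xy)=\exp_y(2\log_yx)$, the map $\mu$, read in the chart $\log$, has expansions of the same kind in each variable separately. So its partial derivatives are approximated in operator norm, within $Ct$, by difference quotients of step $t$. As $\mu$ is Lipschitz on bounded sets, the partial derivatives at two points at distance $\delta$ differ by at most $C(t+\delta/t)$ for all $t\in(0,1]$. They are therefore continuous and $\mu$ is $C^1$. The same argument shows that $f$ is $C^1$. Finally, $g\in G$ is linear in the charts $\log_x$ and $\log_{gx}$.
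\end{proof}

\subsection{The Jacobi operator}
In particular $(v,x)\mapsto\tau_vx$ is $C^1$. We identify the tangent space at $o$ with $\p$ and define bounded operators on $\p$ by
\[\Phi(v)w=\frac d{ds}\Big|_0\tau_{-v}\tau_{sw}\exp v,\qquad\Psi(v)w=\frac d{ds}\Big|_0\tau_{-v}\exp(v+sw).\]
They depend continuously on $v$ in operator norm, and $\Phi(0)=\Psi(0)=\mathrm{Id}$. The operator $\Psi(v)$ is invertible, with inverse $d_o(\log\circ\tau_v)$. Conjugation by $\sigma_o$ shows that $\Psi(-v)=\Psi(v)$.

\begin{lemm}\label{identities}
Let $u,v\in\p$ and write $\tau_u\tau_{\pm v}=\tau_{z_\pm}k_\pm$ with $z_\pm\in\p$ and $k_\pm\in K$. Then
\begin{gather}
2\Phi(v)\Phi(u)=k_+^{-1}\Phi(z_+)+k_-^{-1}\Phi(z_-),\label{cosine}\\
\Psi(2v)=\Phi(v)\Psi(v),\label{sine}
\end{gather}
and $\Psi(v)$ is self-adjoint.
\end{lemm}
\begin{proof}
If $c$ is a $C^1$ curve with $c(0)=o$, then $\sigma_{c(s)}\sigma_o=\tau_{2\log c(s)}$, and so
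\begin{equation}\label{deriv}
\frac d{ds}\Big|_0\tau_{-v}\sigma_{c(s)}\sigma_o\exp v=2\Phi(v)c'(0).
\end{equation}
Take first $c(s)=g_so$ with $g_s=\tau_{-u}\tau_{sw}\tau_u$. Then $c'(0)=\Phi(u)w$ and $\sigma_{c(s)}=g_s\sigma_og_{-s}$. Differentiating the two occurrences of $s$ separately, the left-hand side of \eqref{deriv} is the sum of the derivatives at $0$ of $\tau_{-v}g_s\tau_vo$ and of $\sigma_o\tau_vg_{-s}\tau_{-v}o$. The second one equals the derivative of $\tau_vg_s\tau_{-v}o$. Since $\tau_{\mp v}g_s\tau_{\pm v}o=k_\pm^{-1}\tau_{-z_\pm}\tau_{sw}\exp z_\pm$, we obtain \eqref{cosine}.

Take now $c(s)=\tau_{-v}\exp(v+sw)$. Then $\tau_{-v}\sigma_{c(s)}\sigma_o\exp v=\tau_{-2v}\exp(2v+2sw)$, and \eqref{deriv} gives \eqref{sine}.

Finally, let $\varphi(s,t)=\frac12d(\exp sw,\tau_v\exp tw')^2$. By \eqref{firstvar},
\[\partial_s\varphi=-\langle w,\log(\tau_{-sw}\tau_v\exp tw')\rangle,\qquad\partial_t\varphi=-\langle w',\log(\tau_{-tw'}\tau_{-v}\exp sw)\rangle .\]
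Both are $C^1$, so $\varphi$ is $C^2$. The equality of the mixed derivatives at $(0,0)$ reads $\langle w,\Psi(v)^{-1}w'\rangle=\langle w',\Psi(-v)^{-1}w\rangle$.
\end{proof}

\begin{prop}\label{metric}
The space $X$ is isometric to a Riemannian symmetric space.
\end{prop}
\begin{proof}
When $u$ and $v$ are collinear, $k_\pm=1$ and $z_\pm=u\pm v$. So \eqref{cosine} says that $t\mapsto\Phi(tv)$ solves d'Alembert's equation. A norm continuous solution equal to the identity at $0$ has a bounded generator \cite[\S3.14]{ABHN}: there is a unique bounded operator $J_v$ such that
\[\Phi(tv)=\sum_{n\geq0}\frac{t^{2n}J_v^n}{(2n)!}.\]
Clearly $J_{tv}=t^2J_v$. We have $\Phi(v)-\mathrm{Id}=J_v\int_0^1(1-s)\Phi(sv)\,ds$, and the integral is invertible for small $v$. Hence $v\mapsto J_v$ is norm continuous near $0$, and then everywhere by homogeneity. By \eqref{sine} and the formula $\prod_{k\geq1}\cosh(z/2^k)=\sinh(z)/z$,
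\begin{equation}\label{series}
\Psi(v)=\lim_{k\to\infty}\Phi(v/2)\cdots\Phi(v/2^k)=\sum_{n\geq0}\frac{J_v^n}{(2n+1)!}.
\end{equation}
Since $\Psi(tv)$ is self-adjoint for all $t$, so is $J_v$.

We now show that $J_v$ is quadratic in $v$. Apply \eqref{cosine} to $\epsilon u$ and $\epsilon v$. As $k_\pm$ is orthogonal,
\[2|\Phi(\epsilon v)\Phi(\epsilon u)w|^2\le|\Phi(z_+)w|^2+|\Phi(z_-)w|^2 .\]
By Lemma \ref{C1}, $z_\pm=\log(\tau_{\epsilon u}\exp(\pm\epsilon v))=\epsilon(u\pm v)+o(\epsilon)$. Comparing the terms in $\epsilon^2$ gives
\[2J_u+2J_v\le J_{u+v}+J_{u-v}.\]
The same inequality for the pair $(u+v,u-v)$ is the reverse one. So the continuous map $J$ satisfies the parallelogram law, and it is the restriction to the diagonal of a bounded bilinear map.

By \eqref{series}, $\Psi$ is analytic, and $g_v(w,w)=|\Psi(v)w|^2$ is a smooth Riemannian metric on $\p$. Since $d(\exp v,y)=|\log\tau_{-v}y|$, the $g$-length of a $C^1$ curve in $\p$ is the length of its image under $\exp$. The geodesics of $X$ are $C^1$ curves, being linear in some chart. So $\exp$ is an isometry from $(\p,g)$ onto $X$. The symmetries are $C^1$ and send geodesics to geodesics, so they are linear in Riemannian normal coordinates. In particular they are smooth, and $d_x\sigma_x=-\mathrm{Id}$.
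\end{proof}

\section{Classification}

\subsection{Sign of the curvature operator}
To apply the classification of \cite{D15}, we must pass from the sectional curvature to the curvature operator. Whether this is possible is asked in \cite[\S1.1]{D15}. We need only the nonpositive case.

An element $e$ of a complex Lie algebra $\mathfrak l$ is \emph{extremal} if $[e,[e,\mathfrak l]]\subseteq\C e$. A.~Cohen, A.~Steinbach, R.~Ushirobira and D.~Wales \cite[Theorem 4.1]{CSUW}, building on work of E.~Zel'manov and A.~Kostrikin \cite{ZK}, proved that \emph{a Lie algebra generated by finitely many extremal elements has finite dimension}.

\begin{prop}\label{operator}
A Riemannian symmetric space with nonpositive sectional curvature has nonpositive curvature operator.
\end{prop}
\begin{proof}
The tangent space $\p$ is a Lie triple system with bounded triple product $[[x,y],z]$, in which each $[x,y]$ acts as a skew-symmetric derivation \cite[\S3.2]{D15}. The operator $R_v=\ad(v)^2|_\p$ is self-adjoint and nonnegative. The symmetries of the Riemann tensor give $\langle R_vw,w\rangle=\langle R_wv,v\rangle$, and they show that the adjoint of $\ad(x)\ad(y)|_\p$ is $\ad(y)\ad(x)|_\p$. Thus
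\[N(v)=\|R_v\|^{1/2}=\sup_{|w|=1}\langle R_wv,v\rangle^{1/2}\]
is a continuous seminorm. It is the support function of the bounded set $S=\{s;\ \langle s,\cdot\rangle\le N\}$.

Let $\mathfrak P\supseteq\p$ be the Hilbert ultrapower of $\p$ along a free ultrafilter on $\N$. It is a Lie triple system with the same properties. Let $\mathfrak K$ be the space of its bounded skew-symmetric derivations, with the operator norm. Then $\mathfrak G=\mathfrak K\oplus\mathfrak P$ is a Banach Lie algebra, with an automorphism $\theta$ equal to $1$ on $\mathfrak K$ and to $-1$ on $\mathfrak P$. Let $\mathfrak L$ be the subalgebra of the complexification $\mathfrak G_\C$ generated by the extremal elements of $\mathfrak G_\C$.

\smallskip\noindent\emph{Claim. If $N(v)=1$ and $N$ is Fr\'echet differentiable at $v$, its gradient $h$ belongs to $\mathfrak L$.}
\smallskip

Let $D=\ad(v)$ and $V=\ker(D-1)\subset\mathfrak G$. Then $V=\{w+[v,w];\ w\in\mathfrak P,\ R_vw=w\}$. This space is nonzero, because $1$ is an approximate eigenvalue of $R_v$ on $\p$. We give $V$ the scalar product of the components $w$. If $w=(w_n)$ is a unit vector with $R_vw=w$ and $|w_n|=1$, then $R_{w_n}v\in S$ by the Cauchy--Schwarz inequality, and $\langle R_{w_n}v,v\rangle$ tends to $1$ along the ultrafilter. By Lemma \ref{smulian}, $R_wv=h$. So for $e=w+[v,w]\in V$,
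\begin{equation}\label{coroot}
[\theta e,e]=2R_wv=2\langle e,e\rangle h .
\end{equation}
Since $D\theta e=-\theta e$, it follows that $[v,h]=0$. So $\ad(h)$ preserves $V$, where it acts as the self-adjoint operator $w\mapsto[h,[v,w]]$. As $\langle[h,[v,w]],w\rangle=\langle h,R_wv\rangle=|h|^2|w|^2$, we get $[h,e]=|h|^2e$ for all $e\in V$.

For $x\in\mathfrak P$ and $U\in\mathfrak K$, we have
\[e^{tD}x=\cosh(t\sqrt{R_v})x+D\,\frac{\sinh(t\sqrt{R_v})}{\sqrt{R_v}}x,\qquad e^{tD}U=U+\int_0^te^{sD}DU\,ds,\]
with $DU\in\mathfrak P$ and $0\le R_v\le1$. By the spectral theorem, the operators $e^{t(D-1)}$, $t\geq0$, are uniformly bounded and converge strongly as $t\to\infty$. Their limit takes values in $V$. In particular $2$ is not an eigenvalue of $D$, so $[V,V]=0$. Conjugating by $\theta$, we see that for each $x\in\mathfrak G_\C$ the vector $e^{-t(D+1)}x$ converges to $\theta f$ for some $f\in V_\C$.

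Let $e\in V_\C$ and $T=\ad(e)^2$. Since $(D-1)T=T(D+1)$, we have $T=e^{t(D-1)}Te^{-t(D+1)}$, and so
\[Tx-T\theta f=e^{t(D-1)}T\big(e^{-t(D+1)}x-\theta f\big)\longrightarrow0 .\]
Extend the scalar product bilinearly to $V_\C$. Polarizing \eqref{coroot} gives $[\theta f,e]+[\theta e,f]=4\langle e,f\rangle h$. As $[e,f]=0$, we conclude that
\[Tx=[[\theta f,e],e]=4\langle e,f\rangle[h,e]-[[\theta e,e],f]=|h|^2\big(4\langle e,f\rangle e-2\langle e,e\rangle f\big).\]
Thus $e$ is extremal if $\dim V=1$ or if $\langle e,e\rangle=0$. If $\dim V\geq2$, the isotropic vectors span $V_\C$. In all cases $V$ and $\theta V$ lie in $\mathfrak L$, and the claim follows from \eqref{coroot}.

Next, let $u\in\p$ with $N(u)=0$. Then $R_wu=0$ for all $w\in\mathfrak P$, so the form $\langle[[u,x],y],z\rangle$ is alternating in $x,y,z\in\mathfrak P$. It vanishes by the Bianchi identity. Hence $[u,\mathfrak P]=0$, so $\ad(u)^2=0$ and $u\in\mathfrak L$.

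The space $\mathfrak L\cap\p$ is dense in $\p$. Indeed, let $u$ be orthogonal to it and suppose that $N(u)>0$. Choose points of differentiability $v_n\to u$. The gradients $h_n$ are bounded and, by the claim and homogeneity, lie in $\mathfrak L$. Then $N(v_n)=\langle h_n,v_n-u\rangle\to0$, a contradiction. So $N(u)=0$, hence $u\in\mathfrak L$ and $u=0$.

By the theorem quoted above, every finite subset of $\mathfrak L\cap\p$ lies in a finite dimensional Lie triple subsystem of $\p$. The proposition is classical in finite dimension, where the Riemann tensor is expressed through the Killing form (see \cite[\S1.1]{D15}). So the inequalities $\sum_{i,j}R(x_i,y_i,x_j,y_j)\geq0$, which express that the curvature operator is nonpositive, hold for finite families in $\mathfrak L\cap\p$. By density, they hold in $\p$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{riemannian}]
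If $\mu$ is uniformly continuous on some $B\times B$, then $X$ is Riemannian by Proposition \ref{metric}. Conversely, assume that $X$ is a Riemannian symmetric space. Along each geodesic issued from $o$, the Killing field of $t\mapsto\tau_{tv}$ is a Jacobi field with initial value $v$ and vanishing initial derivative. The Riemann tensor is uniformly bounded by homogeneity, so $d(\tau_vy,y)\le|v|\cosh(\kappa\,d(o,y))$ for some constant $\kappa$. By homogeneity again, $\mu$ is Lipschitz on bounded sets.

In this case $X$ is simply connected and has nonpositive sectional curvature, since it is CAT(0) (see \cite[\S4.1]{D15}). By Proposition \ref{operator}, its curvature operator is nonpositive. Duchesne's classification \cite[\S1.2]{D15} states that a separable simply connected Riemannian symmetric space with nonpositive curvature operator is a product $\mathcal H\times\prod^2M_i$ of the announced form.
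\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
The flat $E$ of Theorem \ref{structure} has finite dimension. The function
\[\omega_t(y)=\sup_{x\in B(o,t)}d(\sigma_xy,\sigma_oy)\]
is $K$-invariant and $2$-Lipschitz, and it tends to $0$ pointwise as $t\to0$ by Lemma \ref{continuous}. The convergence is thus uniform on the compact set $E\cap B(o,2)$. Since $K\cdot E$ is dense, it is uniform on $B(o,1)$. By homogeneity, $\mu$ is uniformly continuous on $B\times B$ for $B=B(o,1/2)$.

So $X$ has the decomposition of Theorem \ref{riemannian}. Each factor contains a line and $X$ contains no infinite dimensional flat. Hence $\mathcal H$ has finite dimension and there are finitely many $M_i$. The spaces of the list other than the $X_p(\K)$ with $p<\infty$ contain an increasing sequence of flats of unbounded dimension. The closure of its union is an infinite dimensional flat, so these spaces do not occur.
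\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{ABHN} W.~Arendt, C.~Batty, M.~Hieber, F.~Neubrander, \emph{Vector-valued Laplace transforms and Cauchy problems}, 2nd ed., Birkh\"auser, 2011.
\bibitem{BL} Y.~Benyamini, J.~Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol.~1}, Amer. Math. Soc., 2000.
\bibitem{BH} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{BP} H.~Busemann, B.~Phadke, Two theorems on general symmetric spaces, \emph{Pacific J. Math.} 92 (1981), no.~1.
\bibitem{CM} P.-E.~Caprace, N.~Monod, Isometry groups of non-positively curved spaces: structure theory, \emph{J. Topol.} 2 (2009), 661--700.
\bibitem{CSUW} A.~Cohen, A.~Steinbach, R.~Ushirobira, D.~Wales, Lie algebras generated by extremal elements, \emph{J. Algebra} 236 (2001), 122--154.
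\bibitem{D11} B.~Duchesne, \emph{Des espaces de Hadamard sym\'etriques de dimension infinie et de rang fini}, Ph.D. thesis, Universit\'e de Gen\`eve, 2011.
\bibitem{D13} B.~Duchesne, Infinite-dimensional nonpositively curved symmetric spaces of finite rank, \emph{Int. Math. Res. Not.} (2013), 1578--1627.
\bibitem{D15} B.~Duchesne, Infinite dimensional Riemannian symmetric spaces with fixed-sign curvature operator, \emph{Ann. Inst. Fourier} 65 (2015), 211--244; arXiv:1204.6012.
\bibitem{Eff} E.~Effros, Transformation groups and $C^*$-algebras, \emph{Ann. of Math.} 81 (1965), 38--55.
\bibitem{GWY} S.~Gong, J.~Wu, G.~Yu, The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces, \emph{Geom. Funct. Anal.} 31 (2021), 206--267.
\bibitem{Gro} M.~Gromov, Asymptotic invariants of infinite groups, in \emph{Geometric group theory, Vol.~2}, Cambridge Univ. Press, 1993.
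\bibitem{dlH} P.~de la Harpe, \emph{Classical Banach--Lie algebras and Banach--Lie groups of operators in Hilbert space}, Lecture Notes in Math. 285, Springer, 1972.
\bibitem{Hunt} G.~Hunt, A theorem of Elie Cartan, \emph{Proc. Amer. Math. Soc.} 7 (1956), 307--308.
\bibitem{Lyt} A.~Lytchak, Differentiation in metric spaces, \emph{St. Petersburg Math. J.} 16 (2005), 1017--1041.
\bibitem{LN} A.~Lytchak, K.~Nagano, Geodesically complete spaces with an upper curvature bound, \emph{Geom. Funct. Anal.} 29 (2019), 295--342.
\bibitem{Ph} R.~Phelps, \emph{Convex functions, monotone operators and differentiability}, 2nd ed., Lecture Notes in Math. 1364, Springer, 1993.
\bibitem{Tao} T.~Tao, \emph{Hilbert's fifth problem and related topics}, Amer. Math. Soc., 2014.
\bibitem{ZK} E.~Zel'manov, A.~Kostrikin, A theorem on sandwich algebras, \emph{Trudy Mat. Inst. Steklov.} 183 (1990), 106--111.
\end{thebibliography}
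\end{document}
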